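# Finiteness along the lines of the Adams spectral sequence, and the New Doomsday Conjecture in filtration three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that each line of the cohomology of the mod 2 Steenrod algebra is spanned by products of members of finitely many Sq⁰-families. We then show that, on any fixed line and page of the Adams spectral sequence of the sphere, the differentials in a finite range of stems determine those in all stems. Finally, we prove Minami's New Doomsday Conjecture in Adams filtration 3.

## 1. Introduction

We work at the prime 2. Write $\mathrm{Ext}^{s,t}=\mathrm{Ext}_A^{s,t}(\mathbb F_2,\mathbb F_2)$ for the Adams $E_2$-page of the sphere, and $\alpha(t)$ for the number of ones in the binary expansion of $t$. Frobenius induces a ring map $\mathrm{Sq}^0:\mathrm{Ext}^{s,t}\to\mathrm{Ext}^{s,2t}$. A *family* is a sequence $x_j=(\mathrm{Sq}^0)^jx$.

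Baues and Jibladze [BJ] gave an algorithm for the differential $d_2$, later made efficient by Chua [Chu]. Such computations treat a finite range of stems. The Hopf and Kervaire invariant problems, by contrast, concern an entire line $s=\text{const}$. This paper is about entire lines.

### Previous results

The lines $\mathrm{Ext}^{s,*}$ are known for $s\le5$, by Adams, Wang, Lin and Chen [A, W, L, Che]. For general $s$, the following problems were posed.

- Hưng conjectured that $\mathrm{Sq}^0$ is injective on the image of $(\mathrm{Sq}^0)^{r}$ in $\mathrm{Ext}^{s,*}$, for some $r=r(s)$ [Pr, §2].
- Palmieri asked whether $(\mathrm{Sq}^0)^{-1}\mathrm{Ext}$ is finite-dimensional in each bidegree [P].
- Kuhn conjectured that $\mathrm{Ext}^{s,t}=0$ when $\alpha(t)>s$ [Pr, §3].

Minami's *New Doomsday Conjecture* [Mi], in the form stated in [BX], says that only finitely many members of any family of positive filtration survive to $E_\infty$. In filtration 1 this is Adams' theorem [A]. In filtration 2 it was completed by Hill, Hopkins and Ravenel [HHR].

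Burklund and Xu [BX] proved $d_4(h_j^3)=h_0^3g_{j-2}\ne0$ for $j\ge6$. They left open in filtration 3 the infinitely many families
$$h_j^2h_{j+\ell+1}+h_{j+1}h_{j+\ell}^2,\qquad \ell\ge2 .$$
They also conjectured that every nonzero family eventually supports differentials of a fixed length and form.

### New results

**Theorem A.** Let $s\ge1$.

1. $\mathrm{Ext}^{s,t}=0$ if $\alpha(t)>2s$.
2. Let $t=u+2^jw$, where $0\le u<2^{j-2s}$ and $2^{2s}\mid w$. Then
$$\bigoplus_{a+b=s}\mathrm{Ext}^{a,u}\otimes\mathrm{Ext}^{b,w}\to\mathrm{Ext}^{s,t},\qquad x\otimes y\mapsto x\cdot(\mathrm{Sq}^0)^jy,$$
is an isomorphism.
3. Modulo decomposables, $\mathrm{Ext}^{s,*}$ is spanned by the finitely many families that start in degrees $t<2^{8s^2}$.

Taking $u=0$ and $j=1$ shows that $\mathrm{Sq}^0:\mathrm{Ext}^{s,t}\to\mathrm{Ext}^{s,2t}$ is bijective when $2^{2s}\mid t$. This proves Hưng's conjecture, with $r(s)=2s$, and answers Palmieri's question affirmatively. Part 1 is Kuhn's conjecture up to a factor of 2.

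In the situation of part 2, put $t^+=u+2^{j+1}w$. This inserts one zero into a long run of zeros. There is a *stretching isomorphism*
$$\mathrm{Ext}^{s,t}\cong\mathrm{Ext}^{s,t^+},\qquad x\cdot(\mathrm{Sq}^0)^jy\mapsto x\cdot(\mathrm{Sq}^0)^{j+1}y .$$
By the *graph of $d_r$* we mean the set of pairs $(x,y)$ of $E_2$-classes that survive to $E_r$ and satisfy $d_r[x]=[y]$.

**Theorem B.** Fix $s\ge1$ and $r\ge2$. There is an integer $g\ge2(s+r)$ with the following property. If $t=u+2^jw$, where $0\le u\le2^{j-g}-r$ and $2^g\mid w$, then stretching identifies the graphs of $d_r$ in
$$\mathrm{Ext}^{s,t}\times\mathrm{Ext}^{s+r,t+r-1}\quad\text{and}\quad\mathrm{Ext}^{s,t^+}\times\mathrm{Ext}^{s+r,t^++r-1}.$$

By Theorem A(1), every large $t$ with $\mathrm{Ext}^{s,t}\neq0$ has a long run of zeros. So $d_r$ on the whole $s$-line is determined by its values in finitely many stems.

**Corollary.** For every family $(x_j)$ of nonzero classes of positive filtration, exactly one of the following holds.

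- There are an integer $r$, classes $c_1,\dots,c_m$ and families $(y_{k,j})_j$ such that $d_rx_j=\sum_kc_ky_{k,j}\ne0$ for all large $j$.
- For every $r$, the class $x_j$ survives to $E_r$ for all large $j$.

In particular, the length of the differential on $h_j^2$, which is still unknown [Ma], is eventually constant or tends to infinity.

**Theorem C.** The New Doomsday Conjecture holds in filtration 3: only finitely many members of any family in $\mathrm{Ext}^{3,*}$ survive to nonzero classes of $E_\infty$.

We do not prove the conjecture in filtration 4 or above, nor determine the differentials responsible for Theorem C. The constant in Theorem B is not explicit.

## 2. Proof of Theorem A

The idea is to compute Ext one binary digit at a time. The intermediate coefficients are polynomial functors, and their degrees fall unless cohomological degree is spent.

### Conventions

Let $A_*=\mathbb F_2[\xi_1,\xi_2,\dots]$ be the dual Steenrod algebra and $A^{(j)}=\mathbb F_2[\xi_1^{2^j},\xi_2^{2^j},\dots]$. Comodules are graded in degrees $\ge0$, and $\Sigma$ shifts this grading. Put $H^n(M)_t=\mathrm{Ext}_{A_*}^{n,t}(\mathbb F_2,M)$. The doubling functor $\Phi$ doubles degrees and squares the coefficients of the coaction. Thus $\Phi^j$ turns $A_*$-comodules into $A^{(j)}$-comodules.

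Let $\mathbf R_j$ be the derived functor of primitives for $A_*/\!/A^{(j)}$, with values in complexes of $A^{(j)}$-comodules. Taking primitives preserves cofree comodules. Hence $\mathbf R_j$ is the composite of $j$ regraded copies of $\mathbf R_1$, and
$$H^*(M)=\mathrm{Ext}_{A^{(j)}}^*(\mathbb F_2,\mathbf R_jM).$$
In internal degrees below $2^j$, this is just the cohomology of the complex $\mathbf R_jM$.

Say that a complex is *built from* a list of shifted comodules $M[-q]$ if, for each $n$, it is a finite iterated extension of objects on the list and of complexes with cohomology in degrees $>n$. We call $q$ the *cost* of $M[-q]$. The relation is transitive and is preserved by right derived functors. If a right derived functor vanishes in degree $n$ on every object of the list, it vanishes in degree $n$ on the complex.

Let $V$ be the comodule with basis $v_0,v_1,\dots$, where
$$|v_i|=2^i-1,\qquad \psi(v_n)=\sum_i\xi_{n-i}^{2^i}\otimes v_i .$$
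Put $W=V/v_0$, so that $W\cong\Sigma\Phi V$. By a *functor* we mean a homogeneous strict polynomial functor over $\mathbb F_2$ of finite length [FS]. A functor $T$ gives a comodule $T(V)$, and $T(W)\cong\Sigma^{\deg T}\Phi T(V)$.

**Lemma 2.1.** Let $T$ have degree $d$. Then $\mathbf R_1T(V)$ is built from objects $\Sigma^m\Phi T'(V)[-q]$ satisfying:

- $0\le m\le\deg T'$;
- $\deg T'\le d+q$ if $q>0$, and $\deg T'\le\max(d-1,0)$ if $q=0$;
- $m=q$ if $d=0$.

*Proof.* We may assume that $T$ is simple. Statements about algebraic groups below are applied to the span of $v_0,\dots,v_n$ for large $n$, and then passed to the union.

The group scheme $\operatorname{Spec}A_*$ acts on $V$ through the stabilizer $U\rtimes GL(W)$ of $v_0$, where $U=\mathrm{Hom}(W,\mathbb F_2)$. By the coaction formula, its Frobenius kernel is identified with the Frobenius kernel $U_1$ of $U$. So the cohomology comodules of $\mathbf R_1T(V)$ are the groups $H^q(U_1;T(\mathbb F_2\oplus W))$.

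The cobar complex shows that each of these is a direct sum of functors of $W$. The filtration by polynomial degree is stable under $U\rtimes GL(W)$, and $U$ acts trivially on its quotients. These quotients are therefore comodules $T'(W)=\Sigma^{\deg T'}\Phi T'(V)$.

Write $T(\mathbb F_2\oplus W)=\bigoplus_{i\le d}T_i(W)$ with $\deg T_i=i$. Since $H^*(U_1;\mathbb F_2)=\mathrm{Sym}^*W$, the composition factors of $H^q$ occur in the functors $\mathrm{Sym}^q\otimes T_i$. This proves everything except the case $q=0<d$.

For that case use Steinberg's tensor product theorem [J, II.3.17]. It gives $T(V)=L(V)\otimes\Phi L'(V)$, where $L$ is simple with 2-restricted highest weight and $d=\deg L+2\deg L'$. The $U_1$-invariants are $L(V)^{U_1}\otimes\Phi L'(V)$.

Let $N\subset GL(V)$ be the unitriangular group. The module $L(V)$ stays simple on the Frobenius kernel of $GL(V)$, and its $N_1$-invariants are the highest weight line [J, II.3.10, II.3.15]. Each nonzero homogeneous component of $L(V)^{U_1}$ is a $GL(W)$-module, so it contains a nonzero $N_1$-invariant. Hence there is only one such component, the one containing the highest weight vector.

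If $L$ is nonconstant, that vector has positive degree in $v_0$. So $L(V)^{U_1}=L''(W)$ with $\deg L''\le\max(\deg L-1,0)$. Thus
$$H^0=\Sigma^{\deg L''}\Phi(L''\otimes L')(V),\qquad \deg L''+\deg L'<d.\qquad\square$$

### Paths

A *path from height $Q_0\geq 0$* is a finite sequence of pairs $(q_a,m_a)_{0\le a<j}$ of nonnegative integers such that, with
$$Q_{a+1}=\max(Q_a+2q_a-1,\,0),$$
we have $m_a\le Q_{a+1}$, and $m_a>0$ whenever $Q_a=0<q_a$. Its *cost* is $\sum q_a$ and its *value* is $\sum m_a2^a$. A path can always be extended by pairs $(0,0)$.

Iterating Lemma 2.1 gives the first assertion below. The second follows by taking $2^j>t$.

**Lemma 2.2.** Let $\deg T\le Q_0$. Then $\mathbf R_jT(V)$ is built from objects $\Sigma^m\Phi^jT'(V)[-q]$, each associated with a path from height $Q_0$ of length $j$, cost $q$ and value $m$, with $\deg T'\le Q_j$. If $H^n(T(V))_t\ne0$, then $t$ is the value of a path from height $Q_0$ of cost $n$. $\square$

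Consider a path from height 0, extended until it ends at height 0. A *block* is an interval $[a,a')$ with $Q_a=0<q_a$, where $a'$ is the next index of height 0.

Inside a block the height changes by exactly $2q_i-1$ at step $i$. So a block of cost $\sigma$ has length $2\sigma$. The height falls by at most one per step, so $m_i\le a'-i-1$, and therefore
$$0<\sum_{a\le i<a'}m_i2^i<2^{a'} .$$
This sum is divisible by $2^a$, and $m_i=0$ outside the blocks. We have proved:

**Lemma 2.3.** For a path from height 0 of cost $s$, the blocks are disjoint and have total length $2s$. Every binary one of the value lies in a block, and every block contains such a one. $\square$

### Proof of the theorem

Part 1 follows from Lemmas 2.2 and 2.3.

For part 2, the digits of $t$ in positions $j-2s,\dots,j+2s-1$ are zero. If $Q_j>0$, then position $j$ lies in a block. Hence Lemma 2.3 gives:

$(*)$ Every path from height 0 of value $t$ and cost at most $s$ has $Q_j=0$.

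For an $A^{(j)}$-comodule $M$, the part $M_u$ in degree $u<2^j$ is a trivial subcomodule, and $M\mapsto M_u$ is exact. For a complex $M$ put
$$h^n(M)=\mathrm{Ext}^{n,t}_{A^{(j)}}(\mathbb F_2,M/M_u).$$
We claim that $h^n(\mathbf R_j\mathbb F_2)=0$ for $n\le s$. It suffices to check this on the objects $M=\Sigma^m\Phi^jT'(V)[-q]$ of Lemma 2.2 with $q\le s$.

Suppose $Q_j=0$. Then $T'$ is constant and $m<2^j$. So $M/M_u$ is either zero or concentrated in a degree not congruent to $t$ modulo $2^j$. In both cases $h^*(M)=0$.

Suppose $Q_j>0$. The block containing $j$ starts after position $j-2s$, so $m>u$ and $M_u=0$. Thus $h^n(M)=H^{n-q}(T'(V))_{(t-m)/2^j}$. If this were nonzero, Lemma 2.2 would extend our path to one of cost $n$ and value $t$, contradicting $(*)$. This proves the claim.

Consequently $(\mathbf R_j\mathbb F_2)_u\to\mathbf R_j\mathbb F_2$ induces an isomorphism on $\mathrm{Ext}^{s,t}_{A^{(j)}}$. The source is a complex of trivial comodules with cohomology $\mathrm{Ext}^{*,u}$. The induced map is linear over $\mathrm{Ext}_{A^{(j)}}(\mathbb F_2,\mathbb F_2)$, which acts on $\mathrm{Ext}^{*,*}$ through $(\mathrm{Sq}^0)^j$. So it is the map of part 2.

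For part 3, suppose $\mathrm{Ext}^{s,t}\ne0$. If two consecutive ones of $t$ are separated by at least $4s$ zeros, part 2 shows that the group is decomposable. If $2^{2s+1}\mid t$, the group is $\mathrm{Sq}^0\,\mathrm{Ext}^{s,t/2}$. In the remaining cases, part 1 puts the top digit of $t$ in position at most $2s+4s(2s-1)<8s^2$. $\square$

## 3. Proof of Theorem B

We compare the Adams resolution with a model that does not depend on the lengths of the gaps. The model uses a graded, associative version of Lurie's spherical Witt vectors [Lu2, §5.2]. The comparison uses ultraproducts, in the spirit of [BSS].

### Lifting perfect rings

Let $\mathbb D=\mathbb N[1/2]$. Call a connective $\mathbb D$-graded $\mathbb E_1$-ring $\mathcal T$ *admissible* if:

- $\pi_0\mathcal T$ is commutative and 2-adically complete in each weight;
- each $\pi_i\mathcal T$ with $i>0$ is a symmetric $\pi_0\mathcal T$-bimodule killed by a power of 2.

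Let $M$ be a direct sum of copies of $\mathbb D$, graded by a homomorphism $M\to\mathbb D$, and put $B=\mathbb F_2[M]$. Let $\mathbb W(B)$ be the weightwise 2-completion of the monoid ring $\mathbb S[M]$. It is admissible, and $\pi_0\mathbb W(B)/2=B$.

**Lemma 3.1.** For admissible $\mathcal T$, the space of graded $\mathbb E_1$-maps $\mathbb W(B)\to\mathcal T$ is equivalent to the set of graded ring maps $B\to\pi_0\mathcal T/2$.

*Proof.* As $\mathcal T$ is weightwise 2-complete, we may replace $\mathbb W(B)$ by $S'=\mathbb S[M]$. The 2-adic tower of $\pi_0\mathcal T$ and the Postnikov tower of $\mathcal T$ consist of square-zero extensions [Lu1, §7.4.1]. Their fibers are shifts of discrete symmetric bimodules $N$ killed by powers of 2.

The associative cotangent complex of $S'$ is $J=\mathrm{fib}(S'\wedge S'\to S')$ [Lu1, §7.3.5]. So it suffices to show that the spectrum of bimodule maps $J\to N$ vanishes.

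Since $N$ is discrete and symmetric, this is the spectrum of $S'$-module maps from $J'=J\wedge_{S'\wedge S'}S'$ to $N$. The mod 2 homology of $J'$ is that of the fiber of $B\to B\otimes^{\mathbf L}_{B\otimes B}B$. It vanishes, because $B$ is the colimit of a polynomial ring along Frobenius, and Frobenius kills differential forms of positive degree. As $J'$ is bounded below, 2 acts invertibly on it. But 2 acts nilpotently on $N$, so the mapping spectrum is zero. $\square$

Let $Y^\bullet=(H\mathbb F_2)^{\wedge(\bullet+1)}$ be the Adams resolution. Each $\pi_*Y^n=A_*^{\otimes n}$ is a polynomial ring. Let $B^n$ be its colimit along Frobenius, graded by $\mathbb D$.

By Lemma 3.1, $B^\bullet$ lifts to a cosimplicial graded $\mathbb E_1$-ring $X^\bullet=\mathbb W(B^\bullet)$. Write $X_w^\bullet$ for its part of weight $w$. Put
$$\widehat H^{s,w}=H^s(B^\bullet)_w=\operatorname*{colim}_j\mathrm{Ext}^{s,2^jw}.$$
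By Theorem A this system is eventually constant. So $\widehat H^{s,w}$ is finite, and each $y$ in it has a well-defined representative $y_j\in\mathrm{Ext}^{s,2^jw}$ for large $j$.

### The comparison

Fix positive integers $w_1,\dots,w_m$, with $m\ge1$. Let $\widehat E_r$ be the spectral sequence of the cosimplicial spectrum $Y^\bullet\wedge X^\bullet_{w_1}\wedge\dots\wedge X^\bullet_{w_m}$. The mod 2 homology of $X^n_w$ is $B^n_w$, in degree zero. So the Eilenberg–Zilber theorem gives
$$\widehat E_2^{*,i}=\mathrm{Ext}^{*,i}\otimes\widehat H^{*,w_1}\otimes\dots\otimes\widehat H^{*,w_m}.$$

**Proposition 3.2.** Let $t(\nu)=\sum_k2^{a_k(\nu)}w_k$, where $a_1(\nu)$ and all differences $a_{k+1}(\nu)-a_k(\nu)$ tend to infinity with $\nu$. Fix $s$, $r$ and $i\in\mathbb Z$. For all large $\nu$, the map
$$\mu_\nu:\widehat E_2^{s,i}\to\mathrm{Ext}^{s,t(\nu)+i},\qquad c\otimes y_1\otimes\dots\otimes y_m\mapsto c\prod_k(y_k)_{a_k(\nu)},$$
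is bijective. So is its analogue in bidegree $(s+r,i+r-1)$, and together they identify the graphs of $d_r$.

*Proof.* For $i\ge0$, bijectivity follows by iterating Theorem A(2). For $i<0$ the source is zero, and so is the target, because $\alpha(t(\nu)+i)\to\infty$.

Fix a nonprincipal ultrafilter $\mathcal U$ on the set of indices $\nu$. An ultraproduct of spectra is a filtered colimit of products. It commutes with homotopy groups and finite limits. Hence it commutes with forming $E_2$ and the graph of $d_r$ for cosimplicial spectra.

For any $\mathbb E_1$-ring $Y$, the spectra $\tau_{\ge0}\Sigma^{-t}Y$, $t\in\mathbb N$, form a graded $\mathbb E_1$-ring, naturally in $Y$. To see this, smash $Y$ with the free $\mathbb E_1$-ring on $S^{-1}$ in weight one and take connective covers.

Regrade this ring by $w=t/2^{a_k(\nu)}$, extend it by zero to $\mathbb D$, and take the ultraproduct. For each $k$ we get a cosimplicial graded ring $\mathcal T^\bullet$ with
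$$\mathcal T_w^\bullet=\prod\nolimits_{\mathcal U}\tau_{\ge0}\Sigma^{-2^{a_k(\nu)}w}Y^\bullet .$$
It is levelwise admissible, since its homotopy rings are commutative $\mathbb F_2$-algebras.

The formula $b\mapsto(b^{2^{a_k(\nu)}})_\nu$ defines a cosimplicial ring map $B^\bullet\to\pi_0\mathcal T^\bullet$. The mapping spaces of Lemma 3.1 are discrete, so it lifts to a cosimplicial map $X^\bullet\to\mathcal T^\bullet$. Multiplying these maps in $Y^\bullet$ gives
$$Y^\bullet\wedge X^\bullet_{w_1}\wedge\dots\wedge X^\bullet_{w_m}\longrightarrow\prod\nolimits_{\mathcal U}\Sigma^{-t(\nu)}Y^\bullet .$$

On $E_2$ this map is $(\mu_\nu)_\nu$. It is an isomorphism in every bidegree, because a finite group equals its ultrapower. It is therefore an isomorphism of spectral sequences.

There are only finitely many relations between two given finite sets. So $\mu_\nu$ identifies the graphs of $d_r$ for $\mathcal U$-almost all $\nu$. Since $\mathcal U$ was arbitrary, it does so for all but finitely many $\nu$. $\square$

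The Corollary is the case $m=1$, $i=0$. Its two alternatives correspond to whether or not $1\otimes x$ supports a differential in $\widehat E$. That class cannot be a boundary, since $\widehat E_2^{*,i}=0$ for $i<0$.

*Proof of Theorem B.* Suppose there is a sequence of counterexamples $t=u+2^jw$ with $g\to\infty$. In each of them $w>0$, and one of the two Ext groups is nonzero. So $\alpha(t)$ or $\alpha(t+r-1)$ is at most $2(s+r)$.

Pass to a subsequence on which the same alternative holds and the number of ones is constant. We may also assume that the position of the lowest one, and each distance between consecutive ones, is constant or tends to infinity. Then
$$t=i+\sum_{k=1}^m2^{a_k(\nu)}w_k$$
as in Proposition 3.2, with $i\in\mathbb Z$ and the $w_k$ fixed.

The run of zeros around position $j$ has length tending to infinity. So, on a further subsequence, $2^jw$ is the sum of the terms with $k>m'$, for a fixed $m'$. Then $t^+$ is obtained by replacing $a_k$ with $a_k+1$ for $k>m'$.

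For large $\nu$, Proposition 3.2 identifies the graphs of $d_r$ at $t$ and at $t^+$ with the same graph in $\widehat E$. The resulting bijection is stretching. This is a contradiction. $\square$

## 4. A vanishing theorem for symmetric powers

The Adams–Novikov 3-line is not available in the explicit form that [HHR] use for the 2-line. The following estimate replaces that knowledge.

**Proposition 4.1.** For each $s\ge1$ there is a constant $c$ such that $H^n(\mathrm{Sym}^NW)_t=0$ whenever $n\le s$, $2^j\mid t$ and $1\le N\le2^{j-c}$.

*Proof.* We first describe $\mathbf R_1\mathrm{Sym}^dV$. Setting $v_0=1$ identifies $\mathrm{Sym}^dV$ with $\mathrm{Sym}^{\le d}W$. Its $U_1$-cohomology is computed, naturally in $W$, by the Koszul complex
$$\mathrm{Sym}^{\le d}W\otimes\mathrm{Sym}^*W,\qquad \text{with differential }\textstyle\sum_i\partial/\partial v_i\otimes v_i .$$
Without the bound $\le d$ this complex is exact in positive degrees, since $\mathrm{Sym}\,W$ is cofree over $U_1$.

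Separate the complex by total polynomial degree. We find that $H^0=\Phi\,\mathrm{Sym}^{\lfloor d/2\rfloor}V$. For $q>0$, the group $H^q$ is homogeneous of degree $d+q$ in $W$, and there is an exact sequence
$$0\to H^q\to\mathrm{Sym}^dW\otimes\mathrm{Sym}^qW\to\mathrm{Sym}^{d-1}W\otimes\mathrm{Sym}^{q+1}W\to\cdots .$$
By homogeneity, as in Lemma 2.1, the coaction on $H^q$ is induced by that on $W$. So this is an exact sequence of comodules.

Now let $T$ be a functor, and filter $T(V)$ by the $U_1$-trivial comodules $T_i(W)$, $i\le\deg T$. It follows that $\mathbf R_1(\mathrm{Sym}^dV\otimes T(V))$ is built from objects of two kinds:

- (a) $\Sigma^i\Phi\big(\mathrm{Sym}^{\lfloor d/2\rfloor}V\otimes T_i(V)\big)$, of cost 0;
- (b) $\Sigma^{d'+e+i}\Phi\big(\mathrm{Sym}^{d'}V\otimes(\mathrm{Sym}^e\otimes T_i)(V)\big)[-e]$, with $d'\le d$ and $e\ge1$.

Also, $\mathbf R_1\mathrm{Sym}^NW$ is built from the objects $\Sigma^{N+e}\Phi(\mathrm{Sym}^NV\otimes\mathrm{Sym}^eV)[-e]$ with $e\ge0$.

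Start with this last description and iterate, keeping only objects of total cost at most $s$. The auxiliary functor always has degree at most $s$, and at most $s$ steps are of kind (b). So after $a$ steps we have $d\le2^{s+1-a}N$.

Let $a_1$ be least with $2^{a_1}>2^{s+1}N$. After $a_1$ steps, $d=0$. Step number $a$ (counting from 0) contributes at most $s2^a$ to the internal shift, plus at most $2^{s+1}N$ if it is the initial step or of kind (b). So the accumulated shift lies between $N$ and $(2s+1)2^{a_1}$.

From this point Lemma 2.2 applies, with a path from height $s$ of cost at most $s$. Such a path has height at most $3s$ and reaches height 0 within $3s$ steps. By Lemma 2.3, the value of the rest of the path has at most $2s$ binary ones.

Therefore, if $H^n(\mathrm{Sym}^NW)_t\ne0$ with $n\le s$, then
$$t=m+t',\qquad 0<m\le c'N,\qquad t'\ge0,\qquad\alpha(t')\le2s,$$
where $c'$ depends only on $s$. If $2^j\mid t$ and $c'N\le2^{j-2s-1}$, then $t-m$ has ones in all $2s+1$ positions $j-2s-1,\dots,j-1$. This is impossible. $\square$

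## 5. Proof of Theorem C

We follow the detection strategy of Ravenel [R1] and of [HHR]. They detect classes on a finite cyclic group of automorphisms of a formal group. Here we use the product of such a group with its centralizer.

### 5.1. Reduction

By [W], $\mathrm{Ext}^{3,*}$ is spanned by the products $h_ah_bh_c$ and the classes $c_i$. We have $d_2h_i=h_0h_{i-1}^2$ and $d_2c_{i+1}=h_0f_i$ for large $i$ (see [BX, §1]). By Theorem A, multiplication by $h_0$ is injective on $\mathrm{Ext}^{4,t}$ when $t$ is sufficiently divisible by 2.

Lin's description of $\mathrm{Ext}^{4,*}$ [L] then shows that every nonzero family eventually supports a $d_2$, except for $h_a^3$ and the families
$$x=h_{a-1}^2h_b+h_ah_{b-1}^2\in\mathrm{Ext}^{3,t},\qquad b=a+\ell,\quad t=2^a+2^b,\quad\ell\ge2 .$$
This is the reduction recorded in [BX], where the family $h_a^3$ is settled.

Fix $\ell\ge2$. We show that $x$ does not survive for large $a$. We need two further facts from [W, L].

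- The two displayed monomials span $\mathrm{Ext}^{3,t}$, and the second is zero for $\ell=2,3$.
- For $\ell\ge4$, the product $h_{a-1}^2h_{b-1}^2$ is nonzero.

### 5.2. Adams–Novikov representatives

Write $\mathcal E^n(M)=\mathrm{Ext}^{n,t}_{BP_*BP}(BP_*,M)$ and $I=(2,v_1,v_2,\dots)$. We use the following standard facts [R2, §§4.3–4.4].

- The Thom map identifies $BP_*BP/I$ with $A^{(1)}$.
- It identifies $I^N/I^{N+1}$ with $\Phi\,\mathrm{Sym}^NV$, where 2 corresponds to $v_0$.
- The element $t_1$ is primitive, and $\Delta t_2\equiv t_2\otimes1+t_1\otimes t_1^2+1\otimes t_2\pmod{v_1}$.

Thus $\mathcal E^n(I^N/I^{N+1})=H^n(\mathrm{Sym}^NV)_{t/2}$. The Thom map $\mathcal E^n(BP_*/I)\to\mathrm{Ext}^{n,t}$ is $\mathrm{Sq}^0$. For $n\le4$ and large $a$ it is bijective, and we use it to name classes.

Put $q=2^{a-1}$ and $q'=2^{b-1}$. Let $\delta$ be the connecting map of the sequence $BP_*\xrightarrow{2}BP_*\to BP_*/2$, and define
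$$x_0=\delta\big([t_1^q]\,[t_1^{q'}]\big)\in\mathcal E^3(BP_*).$$
Then $2x_0=0$. The cobar differential of $t_1^q$ is $2\,t_1^{q/2}|t_1^{q/2}$ modulo 4, so $x_0$ reduces to $x$ modulo $I$.

Let $c$ be the constant of Proposition 4.1 for $s=4$, and put $N_0=2^{a-1-c}$.

**Lemma 5.1.** For large $a$, every $\varepsilon\in\mathcal E^3(BP_*)$ that vanishes modulo $I$ also vanishes modulo $I^{N_0}$.

*Proof.* The cokernel of $v_0:\mathrm{Sym}^{N-1}V\to\mathrm{Sym}^NV$ is $\mathrm{Sym}^NW$. So Proposition 4.1 shows that
$$2:\mathcal E^n(I^{N-1}/I^N)\to\mathcal E^n(I^N/I^{N+1})$$
is bijective for $n\le4$ and $1\le N\le N_0$. By the five lemma, $2^i:\mathcal E^3(BP_*/I^2)\to\mathcal E^3(I^i/I^{i+2})$ is bijective for $i<N_0$.

The only elements of $\mathcal E^3(BP_*/I)$ that lift to $BP_*/I^2$ are $0$ and $x$. For $\ell=2,3$ there are no others. For $\ell\ge4$, the connecting derivation sends each of the two monomials to $v_0h_{a-1}^2h_{b-1}^2$, which is nonzero by the bijectivity just proved.

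Suppose $\varepsilon$ vanishes modulo $I^i$, where $1\le i<N_0$. Modulo $I^{i+2}$ it then equals $2^i\varepsilon'$ for some $\varepsilon'\in\mathcal E^3(BP_*/I^2)$. The reduction of $\varepsilon'$ modulo $I$ is $0$ or $x$. So modulo $I^{i+1}$ the class $\varepsilon$ equals $0$ or $2^ix_0$, and the latter is also zero. Induct on $i$. $\square$

### 5.3. A detecting homomorphism

Choose $n\ge2$ such that $e=2^{n-1}\ge c+\ell+4$. This choice is independent of $a$. Let $\zeta$ be a primitive $2^n$-th root of unity, and put
$$C=\langle\zeta\rangle,\qquad\mathcal O=\mathbb Z_2[\zeta],\qquad\pi=\zeta-1 .$$
Then $(\pi^e)=(2)$.

Take a formal $\mathcal O$-module of height **two** over $k=\overline{\mathbb F}_2$. We use the following facts from [D, §§1, 4].

- Its universal deformation is defined over $R=\breve{\mathcal O}[[u_1]]$, where $\breve{\mathcal O}$ is the completed maximal unramified extension of $\mathcal O$.
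- Modulo $\pi$, the series $[\pi](X)$ starts with a unit times $u_1X^2$. Modulo $(\pi,u_1)$ it starts with a unit times $X^4$.
- Its automorphism group $G$ is the unit group of the maximal order in a quaternion division algebra over $\mathcal O[1/2]$.

Regard $G$ as a discrete group. It acts on $R_*=R[u^{\pm1}]$, $|u|=2$, where $R_{2i}$ is the $i$-th power of the module of invariant differentials. The central element $\zeta$ acts on $R_{2i}$ by the scalar $\zeta^{\pm i}$.

A 2-typical coordinate gives a map of Hopf algebroids
$$(BP_*,BP_*BP)\to(R_*,\mathrm{Map}(G,R_*)).$$
Since $[2]$ is $[\pi]^e$ up to an automorphism, the elements $2,v_1,\dots,v_{e-1}$ map into $\pi R_*$.

For large $a$, the group $C$ acts trivially on $R_t$. Its cohomology is then computed by the complex of $G$-modules
$$R_t\xrightarrow{0}R_t\xrightarrow{2^n}R_t\xrightarrow{0}\cdots,$$
which projects to $R_t/2^n$ placed in degree 2. Pull back along the multiplication $C\times G\to G$ and apply this projection. We obtain
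$$\lambda:\mathcal E^3(BP_*)\to H^3(C\times G;R_t)\to H^1(G;R_t/2^n).$$

**Proposition 5.2.** For large $a$, every $\tilde x\in\mathcal E^3(BP_*)$ that reduces to $x$ has $\lambda(\tilde x)\ne0$.

*Proof.* **Step 1: $\lambda(\tilde x)=\lambda(x_0)$.** By Lemma 5.1, $\tilde x-x_0$ is represented by a cobar cocycle with coefficients in $I^{N_0}$.

A monomial of degree at most $t\le2^{a+\ell+1}$ has at most $t/2^e\le N_0/2$ factors $v_i$ with $i\ge e$. So each term of the cocycle has at least $N_0/2$ factors among $2,v_1,\dots,v_{e-1}$. Its image is divisible by $\pi^{N_0/2}$, hence by $2^n$ for large $a$. Thus $\lambda(\tilde x-x_0)=0$.

**Step 2: a formula for $\lambda(x_0)$.** Put $z=t_1(\zeta)$ and $f=t_2(\zeta)$. Since $[\zeta](X)$ is the formal sum of $X$ and $[\pi](X)$, the element $z$ is a unit multiple of $u_1$ modulo $\pi$, and $f$ is a unit of $R_*$.

Apply the coproduct formulas for $t_1$ and $t_2$ to the equality $\zeta\gamma=\gamma\zeta$, for $\gamma\in G$. Since $\zeta$ acts trivially modulo $\pi$, we get
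$$\gamma z\equiv z,\qquad \gamma f-f\equiv z\,t_1(\gamma)^2+z^2t_1(\gamma)\pmod\pi.\tag{1}$$

Let $\chi$ generate $H^1(C;\mathbb F_2)$. Then $\chi^2=0$, because $n\ge2$. For large $a$, congruence modulo $\pi$ implies congruence of $q$-th powers modulo 2. Since $t_1(\zeta^i\gamma)\equiv iz+t_1(\gamma)\pmod\pi$, the class $[t_1^q]$ pulls back to $[t_1^q]+\chi z^q$ on $C\times G$.

So $[t_1^q][t_1^{q'}]$ pulls back to a class inflated from $G$ plus $\chi y$, where
$$y(\gamma)=z^q\,t_1(\gamma)^{q'}+z^{q'}t_1(\gamma)^q\in R_t/2 .$$
The inflated class contributes nothing to $\lambda$. Computing the connecting map of $\chi y$ in the complex displayed above gives
$$\lambda(x_0)=[\,2^{n-1}y\,].$$

**Step 3: $y$ is the coboundary of a function with a pole.** In $(R_*/\pi)[z^{-1}]$ define
$$\Theta=z^{2^\ell+1}\sum_{i=0}^{\ell-1}(f/z^3)^{2^i}.$$
By (1), $(\gamma-1)(f/z^3)=(t_1(\gamma)/z)^2+t_1(\gamma)/z$. The sum telescopes:
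$$(\gamma-1)\Theta=z\,t_1(\gamma)^{2^\ell}+z^{2^\ell}t_1(\gamma).$$
The power $\Theta^q$ is well defined modulo 2, and $(\gamma-1)\Theta^q=y(\gamma)$. Since $f$ is a unit, $\Theta$ has a pole of order $2^{\ell-1}-1$ at $u_1=0$. This order is positive because $\ell\ge2$.

**Step 4: invariants have no poles.** An element of $G$ acting trivially on $k[[u_1]]$ gives an automorphism of the formal module over $k((u_1))$. That module has height one, so the element lies in $\mathcal O^\times$. Hence $G$ has infinite image in the group of continuous automorphisms of $k((u_1))$.

It follows that $k((u_1))^G=k$. Otherwise there would be a nonzero invariant $\varphi$ of positive valuation, and the finite extension $k((u_1))/k((\varphi))$ would have infinitely many automorphisms.

By induction on powers of $\pi$, the invariants of $(R/2^n)[u_1^{-1}]$ are the constants $\breve{\mathcal O}/2^n$. By (1), $z^{t/2}$ is invariant modulo $2^n$ for large $a$. So the invariants of $(R_t/2^n)[u_1^{-1}]$ are the constant multiples of $z^{t/2}$. All of them lie in $R_t/2^n$.

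Finally, suppose $2^{n-1}y$ were the coboundary of some $\beta\in R_t/2^n$. Then $2^{n-1}\Theta^q-\beta$ would be invariant, so $2^{n-1}\Theta^q$ would lie in $R_t/2^n$. This contradicts Step 3. $\square$

### 5.4. The homomorphism vanishes on homotopy classes

All spectra are now 2-local. For $1\ne H\subseteq C$, let $\rho_H$ and $\sigma_H$ be the regular and sign representations, and put $MU^{((H))}=N_{C_2}^HMU_{\mathbb R}$. Write $\Xi=MU^{((C))}$. We use the classes $\bar r_i^H$ of [HHR] and their norms $\mathfrak d_m^H=N_{C_2}^H\bar r_{2^m-1}^H$, together with the following results of that paper.

- **(H1)** [§§5.4, 11] A coordinate on our formal group over $R_*$, together with its $C$-translates, determines an equivariant ring map from the underlying homotopy $\pi_*\Xi$ to $R_*$. This map is compatible with the actions on the formal groups. For a 2-typical coordinate, the $r_i^H$ map to the coefficients of the change of coordinate given by the chosen generator of $H$.
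- **(H2)** [§§6, 8] For $H\ne1$, $m\in\mathbb Z$ and $0<i<4$, we have $\pi^H_{-i}(S^{m\rho_H}\wedge\Xi)=0$.
- **(H3)** [§9] The class $u_{2\sigma_H}^{2^m}$ is a permanent cycle after inverting $\mathfrak d_m^H$. So there is an $H$-map $S^{2^{m+1}(1-\sigma_H)}\to(\mathfrak d_m^H)^{-1}MU^{((H))}$ whose underlying class is 1.
- **(H4)** [§10] Let $D_0=\prod_{H\ne1}N_H^C\mathfrak d^H_{m_H}$, with all $m_H\ge1$. For every module over $D_0^{-1}\Xi$, fixed points and homotopy fixed points agree.

Modulo $(\pi,u_1)$, a generator of $H$ acts on the formal group by the identity plus a nonzero endomorphism with zero derivative. That endomorphism starts with a term $X^{2^{m_H}}$ for some $m_H\ge1$. With these choices of $m_H$, the class $D_0$ maps to a unit of $R_*$.

Use the 2-typical coordinate $X$ and the second coordinate $X+uX^2$ to define $\pi_*(\Xi\wedge\Xi)\to R_*$. The standard generator $\bar b_1\in\pi^{C_2}_{\rho_{C_2}}(MU_{\mathbb R}\wedge MU_{\mathbb R})$ then maps to a unit. Put
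$$\Omega=\big(D_0\cdot N_{C_2}^C\bar b_1\big)^{-1}(\Xi\wedge\Xi).$$
We obtain a $C$-equivariant ring map $\kappa:\pi_*\Omega\to R_*$.

For each $\gamma\in G$, the two coordinates and their $\gamma$-translates similarly give a map $\pi_*(\Omega\wedge\Omega)\to R_*$. Since $\gamma$ commutes with $C$, its restrictions to the two factors are $\kappa$ and $\gamma\kappa$. Thus we have a $C$-equivariant map of diagrams of rings with formal groups:
$$\big(\pi_*\Omega\rightrightarrows\pi_*(\Omega\wedge\Omega)\big)\longrightarrow\big(R_*\rightrightarrows\mathrm{Map}(G,R_*)\big).\tag{2}$$

Let $Z$ be the homotopy equalizer of the two unit maps $\Omega^{hC}\rightrightarrows(\Omega\wedge\Omega)^{hC}$.

**Lemma 5.3.** For large $a$, $\pi_{t-3}Z=0$.

*Proof.* Let $F$ be $\Omega$ or $\Omega\wedge\Omega$. A smash power of $MU_{\mathbb R}$ is $MU_{\mathbb R}$ smashed with a wedge of spheres $S^{m\rho_{C_2}}$. Taking norms, a smash power of $\Xi$ is a wedge of spectra $C_+\wedge_H(S^{m\rho_H}\wedge\Xi)$ with $H\ne1$.

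The spectrum $F$ is a telescope of desuspensions of such a smash power by multiples of $\rho_C$. So (H2) and (H4) give $\pi_{-2}F^{hC}=\pi_{-3}F^{hC}=0$.

Consider the virtual representations $\eta$ for which $S^\eta\wedge F$ and $F$ are equivalent as Borel $C$-spectra. They form a group. It contains $\rho_C$, because $N\bar b_1$ is inverted. By norming the maps of (H3), it also contains a 2-power multiple of
$$\mathrm{Ind}_H^C(1-\sigma_H)=2\,\mathrm{Ind}_H^C1-\mathrm{Ind}_{H'}^C1,$$
where $H'\subset H$ has index two. Combining these over the chain of subgroups, it contains a 2-power multiple of $|C|-\rho_C$, and hence a power of 2.

So $F^{hC}$ is periodic, with period a power of 2 independent of $a$. For large $a$ we get $\pi_{t-2}(\Omega\wedge\Omega)^{hC}=0=\pi_{t-3}\Omega^{hC}$. The long exact sequence of the equalizer gives the result. $\square$

**Proposition 5.4.** For large $a$, if $\tilde x\in\mathcal E^3(BP_*)$ detects an element of $\pi_{t-3}\mathbb S$, then $\lambda(\tilde x)=0$.

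*Proof.* Define $Z_{\ge t}$, $Z_{<t}$ and $Z_t$ by applying $\tau_{\ge t}$, $\tau_{<t}$ and $\tau_{[t,t]}$ to the underlying spectra $\Omega$ and $\Omega\wedge\Omega$ before taking homotopy fixed points and the equalizer.

Both spectra have even homotopy. So $\pi_{t-2}Z_{<t}$ is contained in the equalizer of $\pi_{t-2}\Omega\rightrightarrows\pi_{t-2}(\Omega\wedge\Omega)$. This equalizer is zero: $\pi_*\Omega$ is torsion-free, and rationally $v\otimes1=1\otimes v$ forces $v$ to be a scalar. Therefore $\pi_{t-3}Z_{\ge t}$ injects into $\pi_{t-3}Z$, and so vanishes by Lemma 5.3.

If a spectrum $F$ admits an $MU$-module structure, its $MU$-resolution splits. So the natural map
$$\tau_{\ge t}F\to\mathrm{Tot}\,\tau_{\ge t}(MU^{\wedge(\bullet+1)}\wedge F)$$
is an equivalence. The unit maps of $\Omega$ and $\Omega\wedge\Omega$ therefore give a map
$$\mathrm{Tot}\,\tau_{\ge t}MU^{\wedge(\bullet+1)}\to Z_{\ge t}.$$
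On the layer in degree $t$, it induces the map $\mathcal E^3(BP_*)\to\pi_{t-3}Z_t$ given by pulling back cohomology from the moduli stack of formal groups.

Since $\tilde x$ detects a homotopy class, it lifts to $\pi_{t-3}\mathrm{Tot}\,\tau_{\ge t}MU^{\wedge(\bullet+1)}$. So its image in $\pi_{t-3}Z_t$ comes from $\pi_{t-3}Z_{\ge t}=0$.

By (2), $\tilde x$ also has zero image in the third cohomology of the fiber of
$$R\Gamma(C;R_t)\to R\Gamma(C;\mathrm{Map}(G,R_t)).$$
This fiber is the quotient of the double complex computing $H^*(C\times G;R_t)$ by the terms of $G$-degree at least 2. Since $H^3(C;R_t)=0$, its third cohomology is
$$\mathrm{coker}\big(R_t/2^n\to\mathrm{Map}(G,R_t/2^n)\big).$$
This group contains $H^1(G;R_t/2^n)$, and the image of $\tilde x$ in it is $\lambda(\tilde x)$. $\square$

### 5.5. Conclusion

Suppose that $a$ is large and that $x$ detects $\xi\in\pi_{t-3}\mathbb S$. The Adams–Novikov filtration of $\xi$ is odd and at most 3. It is not 1, because the Adams–Novikov 1-line has no nonzero permanent cycles in stems congruent to 5 modulo 8 [R2, §5.3].

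So $\xi$ is detected by some $\tilde x\in\mathcal E^3(BP_*)$. No Adams differential enters $\mathrm{Ext}^{3,t}$, since $\mathrm{Ext}^{1,t-1}=\mathrm{Ext}^{0,t-2}=0$. Hence $\tilde x$ reduces to $x$.

Proposition 5.2 gives $\lambda(\tilde x)\ne0$, while Proposition 5.4 gives $\lambda(\tilde x)=0$. This contradiction proves Theorem C. $\square$

## References

[A] J. F. Adams, *On the non-existence of elements of Hopf invariant one*, Ann. of Math. 72 (1960).

[BJ] H.-J. Baues and M. Jibladze, *Computation of the $E_3$-term of the Adams spectral sequence*, arXiv:math/0407045.

[BSS] T. Barthel, T. Schlank and N. Stapleton, *Chromatic homotopy theory is asymptotically algebraic*, Invent. Math. 220 (2020).

[BX] R. Burklund and Z. Xu, *The Adams differentials on the classes $h_j^3$*, arXiv:2302.11869.

[Che] T.-W. Chen, *Determination of $\mathrm{Ext}_A^{5,*}(\mathbb Z/2,\mathbb Z/2)$*, Topology Appl. 158 (2011).

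[Chu] D. Chua, *The $E_3$ page of the Adams spectral sequence*, arXiv preprint, 2021.

[D] V. G. Drinfeld, *Elliptic modules*, Mat. Sb. 94 (1974).

[FS] E. Friedlander and A. Suslin, *Cohomology of finite group schemes over a field*, Invent. Math. 127 (1997).

[HHR] M. A. Hill, M. J. Hopkins and D. C. Ravenel, *On the nonexistence of elements of Kervaire invariant one*, Ann. of Math. 184 (2016).

[J] J. C. Jantzen, *Representations of Algebraic Groups*, 2nd ed., AMS, 2003.

[L] W.-H. Lin, *$\mathrm{Ext}_A^{4,*}(\mathbb Z/2,\mathbb Z/2)$ and $\mathrm{Ext}_A^{5,*}(\mathbb Z/2,\mathbb Z/2)$*, Topology Appl. 155 (2008).

[Lu1] J. Lurie, *Higher Algebra*, 2017.

[Lu2] J. Lurie, *Elliptic Cohomology II: Orientations*, 2018.

[Ma] J. P. May, *A brief note on the Hopf and Kervaire invariant one problems*, arXiv:2609.18942.

[Mi] N. Minami, *The Adams spectral sequence and the triple transfer*, Amer. J. Math. 117 (1995).

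[P] J. H. Palmieri, *The Lambda algebra and $\mathrm{Sq}^0$*, Geom. Topol. Monogr. 11 (2007).

[Pr] C. Broto, N. H. V. Hưng, N. J. Kuhn, J. H. Palmieri, S. Priddy and N. Yagita, *Algebraic Topology (Hanoi, August 2004): The problem session*, Geom. Topol. Monogr. 11 (2007), 435–441.

[R1] D. C. Ravenel, *The non-existence of odd primary Arf invariant elements in stable homotopy*, Math. Proc. Cambridge Philos. Soc. 83 (1978).

[R2] D. C. Ravenel, *Complex Cobordism and Stable Homotopy Groups of Spheres*, 2nd ed., AMS, 2004.

[W] J. S. P. Wang, *On the cohomology of the mod-2 Steenrod algebra and the non-existence of elements of Hopf invariant one*, Illinois J. Math. 11 (1967).
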